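# The Eckmann–Ruelle conjecture for non-invertible maps, in infinite dimensions, and with continuous noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that compactly supported ergodic hyperbolic measures of $C^{1+\alpha}$ maps are exact dimensional, with no invertibility or non-degeneracy assumption. The phase space may be a manifold or, when the derivatives are compact, a separable Banach space. We prove the same for semiflows, and for stationary measures of random diffeomorphisms whose driving measure need not be discrete. The last result answers, for exact dimensionality, a question of Brown and Rodriguez Hertz. The proof uses no invariant manifolds.

## 1. Introduction

Write $\underline d_\mu(x)$ and $\overline d_\mu(x)$ for the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$. The measure $\mu$ is *exact dimensional* if both equal one constant almost everywhere. The Eckmann–Ruelle conjecture, which arose from [ER], asserts this for ergodic measures that are *hyperbolic*, meaning that $0$ is not a Lyapunov exponent.

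### Previous results

* **Diffeomorphisms.** Young [Y] proved the conjecture for surfaces. Barreira, Pesin and Schmeling [BPS] proved it for all $C^{1+\alpha}$ diffeomorphisms, building on Ledrappier and Young [LY].
* **Non-invertible maps.** Shu [S] proved it for non-degenerate $C^2$ endomorphisms of compact manifolds, following Qian and Xie [QX].
* **Infinite dimensions.** Upper bounds on dimension are known [T], as is the entropy characterization of SRB measures for injective maps [BY]. I know of no general exact dimensionality theorem.
* **Stationary measures.** Feng [F] treated affine iterated function systems. Rapaport [R] and Ledrappier and Lessa [LL] treated Furstenberg measures of discrete random walks. Brown and Rodriguez Hertz [BRH] treated random diffeomorphisms with negative exponents, and Brown and Lee [BL] treated the hyperbolic case. Both papers assume a discrete driving measure of finite entropy, and [BRH, §2] states that it remains open whether these hypotheses are needed. Non-discrete driving measures have been treated when there is a single exponent; see [LL] and [Mu].

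### New results

Let $\lambda_1>\lambda_2>\cdots$ be the finite Lyapunov exponents, with multiplicities $m_i$. Let $m_0$ be the multiplicity of the exponent zero. There may be infinitely many exponents, and vectors with exponent $-\infty$ are allowed.

**Theorem A.** *Let $f$ be a $C^{1+\alpha}$ self-map of a finite-dimensional manifold, or a $C^{1+\alpha}$ map with compact derivatives from an open subset of a separable Banach space to that space. Every compactly supported ergodic hyperbolic measure $\mu$ is exact dimensional. Moreover, there are partial dimensions $0\le\gamma_i\le m_i$ with*
$$\dim\mu=\sum_i\gamma_i,\qquad h_\mu(f)=\sum_{\lambda_i>0}\lambda_i\gamma_i .$$

Nothing is assumed about critical points or injectivity.

**Theorem B.** *Let $(S_\tau)_{\tau\ge0}$ be a continuous semiflow on a separable Banach space. Let $\mu$ be an invariant probability measure, not a point mass, with compact support $K$, and suppose that orbits in $K$ are $C^1$ curves. Suppose that some $S_{\tau_1}$ is $C^{1+\alpha}$ near $K$ with compact derivatives, is ergodic for $\mu$, and has $m_0\le1$. Then $\mu$ is exact dimensional.*

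For an ergodic semiflow, all but countably many $S_\tau$ are ergodic. The regularity hypotheses are standard for dissipative equations such as the two-dimensional Navier–Stokes system. Hyperbolicity remains an assumption.

**Theorem C.** *Let $M$ be a closed manifold and let $\eta$ be any probability measure on $\mathrm{Diff}^{1+\alpha}(M)$ with*
$$\int\big(\log^+\|f\|_{C^{1+\alpha}}+\log^+\|Df^{-1}\|_\infty\big)\,d\eta(f)<\infty .$$
*Then every ergodic hyperbolic $\eta$-stationary measure is exact dimensional.*

In particular, the Furstenberg measure of every strongly irreducible proximal random walk on $\mathrm{GL}_d(\mathbb R)$ with finite first moment is exact dimensional.

### The general theorem

Let $X$ be a separable Banach space, and let $K\subset X$ be compact with finite upper box dimension $d_K$. Let $A$ be a standard Borel space. For $a\in A$, let $f_a$ be a $C^1$ map from an open subset of $X$ to $X$. Let $(a_j,x_j)_{j\in\mathbb Z}$ be a stationary ergodic process in $A\times K$ with
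$$x_{j+1}=f_{a_j}(x_j).$$
Write $(\Omega,\mathbb P,T)$ for its sequence space with the shift, $\mu$ for the law of $x_0$, and $L=Df_{a_0}(x_0)$. Write $\operatorname{MI}$ for mutual information. We assume the following.

**(H1)** $L$ is compact and strongly measurable. There are $\alpha\in(0,1]$ and $C:\Omega\to[1,\infty)$ with $\log C\in L^1$ such that $f_{a_0}$ is defined on the closed ball $B(x_0,1/C)$, and on this ball
$$\|Df_{a_0}(z)\|\le C,\qquad \|Df_{a_0}(z)-L\|\le C|z-x_0|^\alpha .$$

**(H2)** $\operatorname{MI}\big(a_{-1};(a_j,x_j)_{j\ge0}\big)<\infty$ and $\operatorname{MI}\big(a_0;(a_{j-1},x_j)_{j\le0}\big)<\infty$.

Condition (H2) is automatic if $H(a_0)<\infty$.

**Theorem D.** *Under (H1) and (H2) there are numbers $\gamma_i\in[0,m_i]$, one for each $\lambda_i\ne0$, such that $\delta=\sum\gamma_i$ is finite and*
$$\delta\le\underline d_\mu(x)\le\overline d_\mu(x)\le\delta+m_0\qquad\text{for $\mu$-a.e. }x .$$
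*The $\gamma_i$ are given by the entropy jumps in (11). The conditional laws of $x_0$ on the strong stable partition $\xi_s$ of §5 are exact dimensional, of dimension $\sum_{\lambda_i<-s}\gamma_i$. The symmetric statement holds for strong unstable partitions.*

These partitions depend on an auxiliary coding. We do not discuss whether the individual $\gamma_i$ do.

### Method

We start from the central device of Rapaport [R, Lemmas 3.3, 4.2, 4.4], which descends from [F] and [LY]. Points with the same one-sided itinerary are partitioned by the exponential rate at which their orbits approach each other. Adding one symbol shifts such a partition, so conditional information becomes a Birkhoff sum. Dimension is then a sum of entropy jumps divided by exponents.

In [R] the jumps are assembled by induction over a finite flag, using transverse coordinates. We replace this induction by one estimate, Proposition 7. It says that, for predicting the symbol at time $-k-1$ from the later symbols, knowing $x_0$ to precision $e^{-t}$ is as good as knowing the stable set of rate $t/k$. Summing over $k$ and applying Bayes' rule gives the measure of a ball. The only geometric input is the three-point inequality of Lemma 3.

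**Conventions.** The parameter $t$ tends to infinity through the integers. Statements about $\omega$ hold almost surely. The points $\omega',\omega''$ range over a fixed invariant set of full measure, and primes denote values at these points. We put $\Delta_j=|x_j-x_j'|$. Terms $o(\cdot)$ may depend on $\omega$, but not on $\omega'$ or $\omega''$.

For a function $g$ on $\Omega$ we write $g_j=g\circ T^j$, and call $g$ *tempered* if $\log g_j=o(|j|)$. Random variables and measurable partitions are identified with the $\sigma$-algebras they generate, modulo null sets.

## 2. Information and cells

For a discrete variable $Q$, let $I(Q\mid\mathcal G)$ be minus the logarithm of the conditional probability of its observed value. If $W$ has a conditional density given $\mathcal G$, relative to a fixed reference measure, let $D(W\mid\mathcal G)$ be the logarithm of that density at $W$. Both satisfy the chain rule. Bayes' rule reads
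$$I(Q\mid\mathcal G)-I(Q\mid\mathcal G\vee W)=D(W\mid\mathcal G\vee Q)-D(W\mid\mathcal G).\tag{1}$$

The next lemma is the likelihood-ratio argument of Algoet and Cover [AC].

**Lemma 1.** *For each $t$, suppose we are given a finite filtration $(\mathcal G_j)$, variables $W_j$ that are $\mathcal G_{j+1}$-measurable and have conditional densities given $\mathcal G_j$, and $\mathcal G_j$-measurable probability densities $\psi_j$. Almost surely, for all large $t$,*
$$\sum_j\log\psi_j(W_j)\le\sum_jD(W_j\mid\mathcal G_j)+2\log t .$$

*Proof.* By successive conditioning, $\prod_j\psi_j(W_j)e^{-D(W_j\mid\mathcal G_j)}$ has expectation at most $1$. Apply Markov's inequality and Borel–Cantelli. ∎

In particular, if $\mathcal G\subset\mathcal G'$, with all objects allowed to depend on $t$, then
$$D(W\mid\mathcal G)\le D(W\mid\mathcal G')+o(t),\qquad I(Q\mid\mathcal G')\le I(Q\mid\mathcal G)+o(t).\tag{2}$$

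In place of dyadic cubes we use cells built by ball growing, as in [LR]. Put $\rho_t=t^{-4}e^{-t}$.

**Lemma 2.** *For all large $t$ there is a partition $Q_t$ of $K$ into at most $e^{(d_K+1)t}$ Borel sets of diameter at most $e^{-t}$, such that for $\mu$-a.e. $x$ and all large $t$,*
$$K\cap B(x,\rho_t)\subset Q_t(x).\tag{3}$$
*Write $Q_t$ also for the random cell $Q_t(x_0)$. For measurable partitions $\zeta_t$ of $\Omega$, the following hold almost surely.*

*(a) If $x_0(\zeta_t(\omega))\subset B(x_0(\omega),\rho_t)$ for large $t$, then $I(Q_t\mid\zeta_t)=0$ for large $t$.*

*(b) If $x_0(\zeta_t(\omega))$ is covered by $e^{dt+o(t)}$ sets of diameter at most $\rho_t$, then $I(Q_t\mid\zeta_t)\le dt+o(t)$.*

*Proof.* Cover $K$ by $N\le e^{(d_K+1)t}$ balls $B(c_i,e^{-t}/4)$, and put $R_1=K$. Given $R_i$, let
$$g(r)=\mu(R_i\cap B(c_i,r))+1/N\in[1/N,2].$$
The interval $[e^{-t}/4,e^{-t}/2]$ contains $\lfloor t^4/8\rfloor$ consecutive intervals of length $2\rho_t$, and $(1+t^{-2})^{\lfloor t^4/8\rfloor}>2N$ for large $t$. So the midpoint $r_i$ of one of them satisfies
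$$g(r_i+\rho_t)\le(1+t^{-2})\,g(r_i-\rho_t).$$
Let the $i$th cell be $R_i\cap B(c_i,r_i)$, and remove it from $R_i$ to obtain $R_{i+1}$.

Call $x$ *padded* if (3) holds. If $x$ is not padded, take the first $i$ for which $B(c_i,r_i)$ meets $K\cap B(x,\rho_t)$. Then $x\in R_i$ and $r_i-\rho_t<|x-c_i|\le r_i+\rho_t$. Such points have total measure at most $\sum_it^{-2}(\mu(i\text{th cell})+1/N)=2t^{-2}$. Borel–Cantelli gives (3), and (a) follows.

For (b), let $N_t$ count the cells whose padded part has positive conditional probability given $\zeta_t$. A set of diameter at most $\rho_t$ contains padded points of at most one cell, so $N_t\le e^{dt+o(t)}$. The probability that $x_0$ is padded and its cell has conditional probability below $1/(t^2N_t)$ is at most $t^{-2}$. Apply Borel–Cantelli. ∎

By (3), the lower and upper limits of $I(Q_t)/t$ are $\underline d_\mu(x_0)$ and $\overline d_\mu(x_0)$. In the same way, $I(Q_t\mid\zeta)/t$ computes the local dimensions of the conditional laws of $x_0$ given a fixed partition $\zeta$.

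## 3. A three-point inequality

We use the semi-invertible Oseledets theorem of González-Tokman and Quas [GQ, Theorem A and §2]. Under (H1) it gives the following. The finite exponents can accumulate only at $-\infty$. If $\theta$ is not an exponent, there is a measurable splitting
$$X=F\oplus\bigoplus_{\lambda_i>\theta}E_i,\qquad \dim E_i=m_i,\quad LE_i=E_i\circ T,\quad LF\subset F\circ T,$$
whose projections have tempered norms. Nonzero vectors of $E_i$ have growth rate $\lambda_i$. Vectors of the closed space $F$ have growth rate at most the largest exponent below $\theta$, or $-\infty$ if there is none.

The classical two-sided theorem applies to $L|E_i$. Indeed, its log-determinant is bounded above by an integrable function and has finite Birkhoff average, so $\log^+\|(L|E_i)^{-1}\|$ is integrable. We write $L^n$ for the iterates of the cocycle.

**Lemma 3.** *Let $\theta_-\le\theta_+$ be numbers that are not exponents. Let $\Pi$ be the projection onto the sum of the $E_i$ with $\theta_-<\lambda_i<\theta_+$. There is a tempered $\ell\ge1$, with $\ell\circ T^{\pm1}\le e\ell$, that has the following property.*

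*Put $r=(C\ell)^{-1/\alpha}$. Say that $\omega'$ follows $\omega$ on $[p,q]$ if $a'_j=a_j$ for $p\le j<q$ and $\Delta_j\le r_j$ for $p\le j\le q$. If $\omega'$ and $\omega''$ both follow $\omega$ on $[p,q]$, then $v_j=x_j'-x_j''$ satisfies*
$$|v_j|\le\ell_j\big(e^{\theta_-(j-p)}|v_p|+e^{-\theta_+(q-j)}|v_q|+|\Pi_jv_j|\big)\qquad(p\le j\le q).\tag{4}$$
*The middle term can be omitted if no exponent exceeds $\theta_+$.*

*Proof.* Choose $\varepsilon\in(0,1)$ so that every exponent is more than $3\varepsilon$ from $\theta_\pm$. Split $X$ at $\theta_-$ and use the usual Lyapunov norms (compare [BD]):
$$\|v\|=\sum_{n\ge0}e^{-n(\theta_--2\varepsilon)}|L^nv|\ \text{ on }F,\qquad \|v\|=\sum_{n\in\mathbb Z}e^{-n\lambda_i-\varepsilon|n|}|L^nv|\ \text{ on }E_i .$$
On $X$, take the maximum over the components. Then $c|v|\le\|v\|\le g|v|$, with a constant $c>0$ and a tempered $g\ge1$.

To see that $g$ can be taken tempered, consider each one-sided sum. Its supremum $G$ over unit vectors is finite by uniform boundedness. For the appropriate sign, $\log G-\log G\circ T^{\pm1}$ is bounded above by an integrable function. Such a coboundary is integrable with mean zero, so $G$ is tempered by Birkhoff's theorem. Replacing $g$ by $\sup_ne^{-\varepsilon|n|}g_n$, which is tempered for the same reason, we may also assume $g\circ T^{\pm1}\le e^\varepsilon g$.

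In these norms, $L$ multiplies lengths by at most $e^{\theta_--2\varepsilon}$ on $F$, and by a factor in $[e^{\lambda_i-\varepsilon},e^{\lambda_i+\varepsilon}]$ on $E_i$. Choose $\kappa>0$ so that, for $\theta=\theta_\pm$,
$$e^{\theta-2\varepsilon}+\kappa\le e^{\theta-\varepsilon},\qquad e^{\theta+2\varepsilon}-\kappa\ge e^{\theta+\varepsilon}.$$
By (H1), $|v_{j+1}-L_jv_j|\le|v_j|/\ell_j$. Taking $\ell$ to be a large constant multiple of $g$, we get $\|v_{j+1}-L_jv_j\|\le\kappa\|v_j\|$.

Fix $\theta\in\{\theta_-,\theta_+\}$. The components of $v_{j+1}$ below $\theta$ have norm at most $e^{\theta-\varepsilon}\|v_j\|$. If $\|v_j\|$ is attained by a component above $\theta$, then so is $\|v_{j+1}\|$, and $\|v_{j+1}\|\ge e^{\theta+\varepsilon}\|v_j\|$. There are therefore three cases.

* If $\|v_j\|$ is attained above $\theta_+$, then $\|v_j\|\le e^{-(\theta_++\varepsilon)(q-j)}\|v_q\|$.
* If it is attained between $\theta_-$ and $\theta_+$, then $\|v_j\|=\|\Pi_jv_j\|$.
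* Otherwise it is attained only in $F$. The same is then true at all earlier times, so $\|v_j\|\le e^{(\theta_--\varepsilon)(j-p)}\|v_p\|$.

Converting to the original norm gives (4). ∎

## 4. Coding

Fix $s_0>0$ such that $[-2s_0,2s_0]$ contains no nonzero exponent. Call $(-s_0,-s_0)$, $(s_0,s_0)$ and $(-s_0,s_0)$ the *basic pairs*. Let $\ell^*$ be the maximum of their functions $\ell$, and put $r^*=(C\ell^*)^{-1/\alpha}$.

We shall enlarge the labels to symbols $Z_j=(a_j,b_j)$, and write $Z_p^q=(Z_p,\dots,Z_q)$. By *time reversal* we mean the substitution
$$T\to T^{-1},\qquad x_j\to x_{-j},\qquad Z_j\to Z_{-1-j},\qquad\lambda_i\to-\lambda_i .$$
Inequality (4), the set of basic pairs, and (H2) are all invariant under this substitution. No inverse of $f_a$ is involved.

**Lemma 4.** *There are a discrete variable $b=b_0$ of finite entropy and a set $\Lambda_0$ of positive measure with the following properties.*

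*(a) If $T^p\omega\in\Lambda_0$ and $Z_j'=Z_j$ for $p\le j<q$, then $\Delta_j\le r_j^*$ for $p\le j<q$.*

*(b) For each $s>0$ there is a measurable $N(\omega)<\infty$ such that, if $q\ge N$, $Z_j'=Z_j$ for $0\le j<q$, and $\Delta_q\le e^{-sq}$, then $\Delta_j\le r_j^*$ for $N\le j\le q$.*

*(c) $\operatorname{MI}\big(Z_{-1};(Z_j,x_j)_{j\ge0}\big)<\infty$.*

*Properties (b) and (c) also hold after time reversal. All properties persist under finite-entropy refinement of $b$.*

*Proof.* (a) We use Mañé's return-time construction [M1]. Let $\Lambda_0=\{\ell^*\le M\}$ with $M$ large, and let $R$ be the return time to $\Lambda_0$. On $\Lambda_0$ put
$$n=\Big\lceil\alpha^{-1}\Big(\log M+R+\sum_{0\le j<R}\log C_j\Big)\Big\rceil,\qquad b=(n,Q_n(x_0)).$$
Off $\Lambda_0$, let $b$ be one extra symbol. By Kac's formula $n$ is integrable on $\Lambda_0$. An integrable positive integer variable has finite entropy, and $\log\#Q_n\le(d_K+1)n$. Hence $H(b)<\infty$.

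Suppose $\omega\in\Lambda_0$, $j<R$, and the symbols agree at times $0,\dots,j$. By induction using (H1),
$$\Delta_j\le C_0\cdots C_{j-1}e^{-n}\le(Me^RC_j)^{-1/\alpha}\le r_j^*\le 1/C_j .$$
Repeating this at each return proves (a).

(b) In forward time, take $N$ beyond the first visit to $\Lambda_0$, and so large that $e^{-sq}\le r_q^*$ for $q\ge N$.

For the reversed statement, suppose that the symbols agree for $-q\le j<0$ and $\Delta_{-q}\le e^{-sq}$. Let $p\ge-q$ be the first visit to $\Lambda_0$. Birkhoff's theorem gives $p+q=o(q)$ and $\sum_{j=-q}^p\log C_j=o(q)$. So for large $q$, induction gives $\Delta_j\le e^{-sq+o(q)}\le r_j^*$ for $-q\le j\le p$. Part (a) covers $p\le j<0$.

(c) Put $Y_k=(a_j,x_j)_{j\ge k}$. By stationarity,
$$H(b_0^n\mid Y_0)=H(b_{-1}^{n-1}\mid Y_{-1})\le H(b)+H(b_0^n\mid Y_{-1}).$$
Thus $\operatorname{MI}(a_{-1};b_0^n\mid Y_0)\le H(b)$ for all $n$. By the chain rule, the quantity in (c) is at most $\operatorname{MI}(a_{-1};Y_0)+2H(b)$. The reversed proof is identical. ∎

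The arguments of §§5–6 use only Lemmas 1–3 and Lemma 4(b),(c). They therefore hold in both time directions.

## 5. Partitions by contraction rate

Call $s>0$ *regular* if $-s$ is not an exponent. A *gap* is a connected component of the set of regular numbers. The next lemma shows that our single coding works for all rates.

**Lemma 5.** *Let $s<s'$ lie in one gap. There are $\beta\in(0,1)$ and a measurable $\Gamma(\omega)<\infty$ such that, if $Z_j'=Z_j$ for $0\le j<q$ and $\Delta_q\le e^{-sq}$, then*
$$\Delta_j\le\Gamma(\omega)e^{-s'j}\qquad(0\le j\le\beta q).$$

*Proof.* Since $K$ is bounded, we may assume that $q$ is large in terms of $\omega$. Put $\sigma=\min(s,s_0)$. Let $p\in[0,q]$ be least such that $\Delta_j\le e^{-\sigma j/4}$ on $[p,q]$. We claim that $p$ is bounded in terms of $\omega$.

Suppose $p$ is large. By temperedness, Lemma 3 for the pair $(-2s_0,-\sigma/2)$ applies on $[p,q]$, with $\Pi=0$. Let $k=\min\big(q,\,p+\lceil\sigma p/(8s_0)\rceil\big)$. Then
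$$\Delta_k\le e^{-\sigma p/2+o(p)}.$$
This is immediate if $k=q$. Otherwise it follows from (4), since
$$e^{-2s_0(k-p)}\Delta_p\le e^{-\sigma p/2},\qquad e^{\sigma(q-k)/2}\Delta_q\le e^{-\sigma p/2}.$$
By Lemma 4(b), we may apply (4) for the basic pair $(-s_0,-s_0)$ on $[N,k]$. It gives
$$\Delta_{p-1}\le e^{o(p)}\big(e^{-s_0p}+e^{\sigma p/8}\Delta_k\big)\le e^{-3\sigma p/8+o(p)}.$$
For large $p$ this contradicts minimality, which proves the claim.

Now choose $s_1<s$ in the same gap. By the claim and temperedness, Lemma 3 for $(-s_2,-s_1)$, where $s_2>s'$ is also in this gap, applies on $[N_1(\omega),q]$ for some $N_1$. Hence
$$\Delta_j\le\ell_j\big(e^{-s_2(j-N_1)}\operatorname{diam}K+e^{-(s-s_1)q}\big)\qquad(N_1\le j\le q).$$
Take $\beta=(s-s_1)/s_2$ and use $\ell_j=e^{o(j)}$. All thresholds are determined by countably many measurable inequalities in $\omega$, so $\Gamma$ can be chosen measurable. ∎

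For regular $s$, define a partition by
$$\xi_s(\omega)=\Big\{\omega':\ Z_j'=Z_j\text{ for all }j\ge0,\quad\limsup_{j\to\infty}\tfrac1j\log\Delta_j<-s\Big\}.$$
Letting $q\to\infty$ in Lemma 5 gives
$$\omega'\in\xi_s(\omega)\ \Longrightarrow\ \Delta_j\le\Gamma(\omega)e^{-s'j}\quad\text{for all }j\ge0 .\tag{5}$$
Thus $\xi_s$ depends only on the gap containing $s$. Let $\xi_0$ be generated by $(Z_j)_{j\ge0}$, and let $\xi_\infty$ be generated by $(Z_j,x_j)_{j\ge0}$. The partitions become finer as $s$ increases.

Let $\xi_s^k=T^k\xi_s$ be the same partition started at time $-k$. Directly from the definition,
$$\xi_s^k=\xi_s\vee Z_{-k}^{-1}\qquad(s<\infty).\tag{6}$$

**Lemma 6.** *Let $s$ be regular.*

*(a) The partition $\xi_s$ is measurable.*

*(b) If $\omega'\in\xi_s^k(\omega)$, then $\Delta_j\le e^{-s(j+k)+o(k)}$, uniformly in $j\ge-k$.*

*(c) Let $\varphi:\Omega\to\mathbb R^d$ be $\xi_s$-measurable and let $\varepsilon>0$. There are sets $\Lambda$ of measure arbitrarily close to $1$ with the following property. If $j$ is large enough, $\omega,\omega'\in\Lambda$ have the same $Z_0^{j-1}$, and $\Delta_j\le e^{-sj}$, then $|\varphi(\omega)-\varphi(\omega')|\le\varepsilon$. This also holds for $s=0$, with no condition on $\Delta_j$.*

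*Proof.* (a) Give $A$ a Polish topology, and fix $s'>s$ in the gap of $s$. By Lusin's theorem there are increasing compact sets $\Lambda_i$, whose union has full measure, on each of which all $Z_j$ are continuous and $\Gamma$ is bounded. By (5), the equivalence relation defining $\xi_s$ is closed on each $\Lambda_i$. So the saturation in $\bigcup_l\Lambda_l$ of a compact subset of $\Lambda_i$ is $\sigma$-compact.

Take the saturations of the sets $\Lambda_i\cap\overline U$, with $U$ in a countable base. They separate the atoms, because every atom meets $\Lambda_i$ in a closed set.

(b) By Birkhoff's theorem there are $k'\le k$ with $k-k'=o(k)$ and $\Gamma(T^{-k'}\omega)$ bounded. Apply (5) at time $-k'$. For $j<-k'$ use $\Delta_j\le\operatorname{diam}K$.

(c) Choose a compact $\Lambda$ as in (a), on which $\varphi$ is also continuous and constant on atoms. If the assertion fails for arbitrarily large $j$, take a limit of offending pairs. By Lemma 5, the two limit points lie in one atom of $\xi_s$; for $s=0$ this is immediate. But their $\varphi$-values differ by at least $\varepsilon$, a contradiction. ∎

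## 6. The main estimate

Let $\nu$ be the law of $Z_0$. We use powers of $\nu$ as reference measures for words. For $s$ regular, $0$ or $\infty$, put
$$J(s)=\operatorname{MI}(Z_{-1};\xi_s).$$
This function is nonnegative, nondecreasing and constant on gaps. It is bounded by Lemma 4(c).

Finiteness of $J(\infty)$ implies that $Z_{-j-1}$ has a conditional density given $\xi_\infty^j$, and hence given any smaller $\sigma$-algebra. By the chain rule, all densities below exist. Also $D(Z_{-1}\mid\xi_s)$ is integrable, with mean $J(s)$.

Let $0\le u<w$, and put
$$k=\lfloor ut\rfloor,\qquad n=\lfloor wt\rfloor,\qquad W=Z_{-n}^{-k-1}.$$
For $s<\infty$, identity (6) and Birkhoff's theorem give
$$D(W\mid\xi_s^k)=\sum_{j=k}^{n-1}D(Z_{-1}\mid\xi_s)\circ T^{-j}=t(w-u)J(s)+o(t).\tag{7}$$

**Proposition 7.** *Let $\mathcal F_t\subset\xi_{s_*}$ be $\sigma$-algebras, where $s_*=0$, or $s_*$ is regular and $s_*\le1/w$. Then*
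$$D\big(W\mid\mathcal F_t\vee Q_t\vee Z_{-k}^{-1}\big)=t\int_u^wJ(1/y)\,dy+o(t).\tag{8}$$
*If $s_*=0$, then also*
$$D(Z_{-n}^{-1}\mid\mathcal F_t)=twJ(0)+o(t).\tag{9}$$

*Proof.* Put $\mathcal G_j=\mathcal F_t\vee Q_t\vee Z_{-j}^{-1}$. The left side of (8) is
$$\Sigma_t(u,w)=\sum_{j=k}^{n-1}D(Z_{-j-1}\mid\mathcal G_j),$$
which is additive in the interval $[u,w]$.

*Step 1: a crude bound.* Lemma 1 with $\psi_j=1$ gives $\Sigma_t(u,w)\ge-o(t)$. Next apply Lemma 1 to the filtration $(\xi_\infty^j)$, taking $\psi_j$ to be the conditional density of $Z_{-j-1}$ given $\mathcal G_j\subset\xi_\infty^j$. With Birkhoff's theorem this gives
$$\Sigma_t(u,w)\le t(w-u)J(\infty)+o(t).$$

The numbers $1/|\lambda_i|$ accumulate only at $0$. We can therefore discard finitely many intervals of arbitrarily small total length and reduce to the case where $u>0$ and $[1/w,1/u]$ lies in one gap. Choose $s<1/w$ and $s'>1/u$ in that gap. Then $\mathcal F_t\subset\xi_s=\xi_{s'}$.

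*Step 2: the upper bound.* By Lemma 6(b), on $\xi_s^k(\omega)$ we have $\Delta_0\le e^{-s'k+o(k)}\le\rho_t$ for large $t$. Lemma 2(a) gives $I(Q_t\mid\xi_s^k)=0$ for large $t$. By (2), (1) and (7),
$$\Sigma_t(u,w)\le D(W\mid\xi_s^k\vee Q_t)+o(t)\le D(W\mid\xi_s^k)+o(t)=t(w-u)J(s)+o(t).$$

*Step 3: the lower bound.* Fix $\varepsilon\in(0,1)$. Mutual information is the supremum over finite quantizations. So there is a finite partition $\{A_l\}$ of the symbol space, with all $\nu(A_l)>0$, such that the class of $Z_{-1}$ has mutual information at least $J(s)-\varepsilon$ with $\xi_s$. Define a probability density by
$$\varphi_\omega(z)=\varepsilon+(1-\varepsilon)\frac{\mathbb P(Z_{-1}\in A_l\mid\xi_s)(\omega)}{\nu(A_l)}\qquad(z\in A_l).$$
The function $G(\omega)=\log\varphi_\omega(Z_{-1}(\omega))$ is bounded, and
$$\mathbb EG\ge J(s)-\varepsilon+\log(1-\varepsilon).$$

Apply Lemma 6(c) to the finite vector $\log\varphi_\omega$, obtaining a set $\Lambda$. Let $\psi_j$ be the average of $\varphi_{T^{-j}\omega'}$ over those $\omega'$ in the atom of $Q_t\vee Z_{-j}^{-1}$ for which $T^{-j}\omega'\in\Lambda$. The average is taken with respect to the conditional measure on the atom. If these points have conditional measure zero, put $\psi_j=1$. Then $\psi_j$ is a $\mathcal G_j$-measurable probability density, and $\psi_j\ge\varepsilon$.

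If $\omega'$ lies in the atom of $\omega$, then $T^{-j}\omega$ and $T^{-j}\omega'$ have the same $Z_0^{j-1}$. Their distance at time $j$ is at most $e^{-t}$, and $e^{-t}\le e^{-sj}$ for $j<n$ because $sw<1$. Hence, for large $j<n$,
$$\psi_j\ge e^{-\varepsilon}\varphi_{T^{-j}\omega}\qquad\text{almost surely on }\{T^{-j}\omega\in\Lambda\}.$$
Lemma 1 and Birkhoff's theorem now give
$$\liminf_t\frac{\Sigma_t(u,w)}t\ge(w-u)\Big(\int_\Lambda G\,d\mathbb P-\varepsilon+\mathbb P(\Lambda^c)\log\varepsilon\Big).$$
Let $\mathbb P(\Lambda)\to1$ and then $\varepsilon\to0$. This proves (8).

The upper bound in (9) follows from (2) and (7). The lower bound is Step 3 with $s=u=0$ and with $Q_t$ omitted. The boundedly many small $j$ are harmless because $\psi_j\ge\varepsilon$. ∎

## 7. Proof of Theorem D

**The dimension formula.** Let $n=\lfloor wt\rfloor$ and $\mathcal F_t\subset\xi_0$. By (1), (8) and (9),
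$$I(Q_t\mid\mathcal F_t)-I(Q_t\mid\mathcal F_t\vee Z_{-n}^{-1})=t\int_0^w\big(J(1/y)-J(0)\big)\,dy+o(t).\tag{10}$$
Take $\mathcal F_t$ trivial. Since $I(Q_t)\le d_Kt+o(t)$ by Lemma 2(b), the integral is at most $d_K$ for every $w$. Letting $w\to\infty$ forces $J(0+)=J(0)$.

For $\lambda_i<0$ define
$$\gamma_i=\frac{J(|\lambda_i|+)-J(|\lambda_i|-)}{|\lambda_i|}\ge0 .\tag{11}$$
For $\lambda_i>0$ use the same formula with the time-reversed function $\tilde J$. Then
$$J(s)-J(0)=\sum_{-s<\lambda_i<0}|\lambda_i|\gamma_i .$$
Fix $w=2/s_0$. The integral in (10) then equals $\sum_{\lambda_i<0}\gamma_i$, and its reversed version equals $\sum_{\lambda_i>0}\gamma_i$. In particular $\delta<\infty$.

Apply the reversed version of (10) with $\mathcal F_t$ trivial, and the forward version with $\mathcal F_t=Z_0^{n-1}$:
$$I(Q_t)-I(Q_t\mid Z_0^{n-1})=t\sum_{\lambda_i>0}\gamma_i+o(t),$$
$$I(Q_t\mid Z_0^{n-1})-I(Q_t\mid Z_{-n}^{n-1})=t\sum_{\lambda_i<0}\gamma_i+o(t).$$
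Adding these gives
$$I(Q_t)=\delta t+I(Q_t\mid Z_{-n}^{n-1})+o(t).\tag{12}$$

Suppose $\omega'$ and $\omega''$ have the same word $Z_{-n}^{n-1}$ as $\omega$. By Lemma 4(a), they follow $\omega$ for the basic pair $(-s_0,s_0)$ on an interval $[-n+o(n),n-1]$. By (4),
$$|x_0'-x_0''|\le e^{-2t+o(t)}+\ell^*(\omega)\,|\Pi(\omega)(x_0'-x_0'')| .$$
The set $\Pi(\omega)K$ is bounded and lies in a space of dimension $m_0$. So the $x_0$-image of this atom is covered by $O_\omega(\rho_t^{-m_0})$ sets of diameter at most $\rho_t$. Lemma 2(b) gives
$$0\le I(Q_t\mid Z_{-n}^{n-1})\le m_0t+o(t).$$
Together with (12), this proves $\delta\le\underline d_\mu\le\overline d_\mu\le\delta+m_0$.

**Conditional measures.** Let $s$ be regular and $n=\lfloor t/s\rfloor$. Lemma 6(b), applied with a larger rate in the same gap, and Lemma 2(a) give $I(Q_t\mid\xi_s^n)=0$ for large $t$. By (1), (6), (7) and (8) with $\mathcal F_t=\xi_s$,
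$$I(Q_t\mid\xi_s)=t\int_0^{1/s}\big(J(1/y)-J(s)\big)\,dy+o(t)=t\sum_{\lambda_i<-s}\gamma_i+o(t).$$
This is the assertion for $\xi_s$. Time reversal gives the unstable case.

**The bound $\gamma_i\le m_i$.** By time reversal we may assume $\lambda_i=-\chi<0$. Choose
$$0<s_1<s<\chi<s'<s_2$$
so that $\lambda_i$ is the only exponent in $[-s_2,-s_1]$. Fix $\beta\in(s'/s_2,1)$, and put $k=\lfloor t/s'\rfloor$.

By Lemma 6(b) and temperedness, for large $t$ every point of $\xi_s^k(\omega)$ follows $\omega$ on $[-\lceil\beta k\rceil,q]$ for the pair $(-s_2,-s_1)$, for every $q>0$. Apply (4) at time $0$ and let $q\to\infty$. The middle term tends to zero because $s_1<s$. The first term is $o(\rho_t)$ because $s_2\beta>s'$. Thus any two points of this atom satisfy
$$|x_0'-x_0''|\le\rho_t/2+\ell(\omega)\,|\Pi(\omega)(x_0'-x_0'')|,$$
where $\Pi$ has rank $m_i$. The $x_0$-image of the atom has diameter at most $e^{-sk+o(k)}$. Lemma 2(b) therefore gives
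$$I(Q_t\mid\xi_s^k)\le m_i(1-s/s')\,t+o(t).$$

Now take $W=Z_{-n}^{-k-1}$ with $n=\lfloor t/\chi\rfloor$. By (1), (2), (7) and (8),
$$\begin{aligned}
I(Q_t\mid\xi_s^k)&\ge D(W\mid Q_t\vee Z_{-k}^{-1})-D(W\mid\xi_s^k)-o(t)\\
&=t\,(1/\chi-1/s')\big(J(s')-J(s)\big)-o(t)\\
&=\gamma_i(1-\chi/s')\,t-o(t).
\end{aligned}$$
Comparing the two bounds and letting $s\uparrow\chi$ gives $\gamma_i\le m_i$. ∎

## 8. Proofs of Theorems A, B and C

To treat a manifold, embed it in $\mathbb R^N$ and precompose each map with a smooth retraction from a tubular neighbourhood. This adds only exponents equal to $-\infty$, and it does not change local dimensions.

### Proof of Theorem A

Let $K=\operatorname{supp}\mu$, so that $f(K)=K$. By Mañé's theorem [M2], a compact set $K=f(K)$ has finite upper box dimension if $f$ is $C^1$ near $K$ with compact derivatives. Take $A$ to be a point and $\Omega$ to be the natural extension. Then (H1) holds with constant $C$, and (H2) is trivial. Theorem D gives everything except the entropy formula.

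Let $s>\theta>0$, with $\theta$ larger than every exponent. Suppose $\omega'$ lies in the atom of $\omega$ for the reversed partition $\tilde\xi_s$. Apply (4) for the pair $(\theta,\theta)$, without its middle term, and let $p\to-\infty$. This gives $\Delta_j=0$ for all sufficiently negative $j$, so $\omega'=\omega$.

Hence $\tilde J(s)=H(b)$, while $\tilde J(0)=H(b)-h(T,b)$. It follows that
$$h(T,b)=\sum_{\lambda_i>0}\lambda_i\gamma_i\le\sum_{\lambda_i>0}\lambda_im_i .$$
This holds for every finite-entropy refinement of $b$, so $h_\mu(f)=h(T)<\infty$. By Rokhlin's generator theorem we may refine $b$ to a generator of finite entropy; the periodic case is trivial. For this coding, $h(T,b)=h_\mu(f)$. ∎

### Proof of Theorem B

Apply the same construction to $f=S_{\tau_1}$. Theorem D gives $\overline d_\mu\le\delta+1$. Put $W=b_{-n}^{n-1}$, with $n$ as in (12). By (12) it suffices to prove
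$$I(Q_t\mid W)\ge t-o(t).$$

The set of points of $K$ with zero velocity is forward invariant under $f$, by the chain rule. If it had full measure, Fubini's theorem would make almost every orbit constant, and $\mu$ would be a point mass. By ergodicity it is therefore null.

Let $\Phi_\tau$ act on $\Omega$ by applying $S_\tau$ to each coordinate. It preserves $\mathbb P$ and commutes with $T$. Realize $\omega$ as $\Phi_\tau\hat\omega$, where $\hat\omega$ has law $\mathbb P$ and $\tau$ is independent and uniform on $[0,1]$.

Let $U$ be the largest dyadic interval containing $\tau$ on which
$$|S_y\hat x_0-S_{y'}\hat x_0|\ge|U|\,|y-y'|\qquad(y,y'\in U).$$
It exists almost surely, since the orbit is $C^1$ and has nonzero velocity at $\tau$. Given $\mathcal G=\sigma(\hat\omega,U)$, the variable $\tau$ is uniform on $U$. Hence $I(Q_t\mid\mathcal G)\ge t+2\log|U|$.

We claim that $I(W\mid\mathcal G)=o(t)$. Fix $\varepsilon\in(0,1/2)$ and a large integer $M$. Predict $W$ by the average, over $y\in\{0,1/M,\dots,(M-1)/M\}$, of the product measures
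$$\bigotimes_{j=-n}^{n-1}\big((1-\varepsilon)\,\mathrm{Dirac}_{b_j(\Phi_y\hat\omega)}+\varepsilon\nu\big).$$
Keep only the term $y=\lfloor M\tau\rfloor/M$. Lemma 1 gives
$$I(W\mid\mathcal G)\le\sum_{j=-n}^{n-1}g_\tau(T^j\hat\omega)+o(t),$$
where
$$g_\tau=-\log(1-\varepsilon)-\mathbf 1_{\{b\circ\Phi_\tau\ne b\circ\Phi_y\}}\log\big(\varepsilon\,\nu\{b\circ\Phi_\tau\}\big).$$
By continuity and Lusin's theorem, $\mathbb P(b\circ\Phi_h\ne b)\to0$ as $h\downarrow0$. Since $H(b)<\infty$, for large $M$ we have $\mathbb Eg_\tau\le3\varepsilon$ for every $\tau$. Birkhoff's theorem and Fubini's theorem prove the claim.

Finally, by (2) and the chain rule,
$$I(Q_t\mid W)\ge I(Q_t\mid W\vee\mathcal G)-o(t)\ge I(Q_t\mid\mathcal G)-I(W\mid\mathcal G)-o(t)\ge t-o(t).$$
Thus $\mu$ is exact dimensional, of dimension $\delta+1$. ∎

### Proof of Theorem C

Let $A=\mathrm{Diff}^{1+\alpha}(M)$, with the Borel structure induced by the $C^1$ topology. Let $(a_j,x_j)$ be the two-sided stationary chain, which is ergodic. The moment assumption gives (H1).

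The second quantity in (H2) is zero, since $a_0$ is independent of the past. The first equals $\operatorname{MI}(a_{-1};x_0)$, since $(a_j)_{j\ge0}$ is independent of $(a_{-1},x_0)$. This is the Furstenberg entropy. Its finiteness is known (see [BRH, §2], following Ledrappier and Crauel), and here is a short proof.

Let $[x]_n$ be the dyadic cube of side $2^{-n}$ in $\mathbb R^N$ that contains $x$. The point $x_{-1}$ is independent of $a_{-1}$ and has the same law as $x_0$. Therefore
$$\begin{aligned}
\operatorname{MI}(a_{-1};[x_0]_n)&=H([x_{-1}]_n\mid a_{-1})-H([x_0]_n\mid a_{-1})\\
&\le H([x_{-1}]_n\mid[x_0]_n,a_{-1})\\
&\le N\int\log^+\|Df^{-1}\|_\infty\,d\eta+O(1),
\end{aligned}$$
uniformly in $n$. Letting $n\to\infty$ proves (H2), and Theorem D applies. ∎

## 9. The hypotheses cannot be dropped

* **Hyperbolicity.** There are smooth counterexamples with a zero exponent [LM].
* **Condition (H2).** Every probability measure on $[0,1]$ is stationary for i.i.d. constant maps.
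* **Compactness of $L$.** On $\ell^2$, let $Ve_n=w_ne_{n+1}$ with $w_n\in\{1/3,1/9\}$. Let $f_a(x)=ae_0+Vx$, with independent fair labels $a\in\{0,1\}$. The attractor has finite box dimension, and a ball of radius $w_0\cdots w_{n-1}$ centred on it has measure comparable to $2^{-n}$. If the two weights alternate on rapidly growing blocks, the local dimension oscillates between $\log2/\log9$ and $\log2/\log3$.

## References

[AC] P. Algoet, T. Cover, *A sandwich proof of the Shannon–McMillan–Breiman theorem*, Ann. Probab. 16 (1988).

[BD] L. Backes, D. Dragičević, *Periodic approximation of exceptional Lyapunov exponents for semi-invertible operator cocycles*, arXiv:1708.00487.

[BL] A. Brown, H. Lee, *Exact dimensionality of hyperbolic stationary measures*, arXiv:2611.41830.

[BPS] L. Barreira, Ya. Pesin, J. Schmeling, *Dimension and product structure of hyperbolic measures*, Ann. of Math. 149 (1999).

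[BRH] A. Brown, F. Rodriguez Hertz, *Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures*, arXiv:2611.41798.

[BY] A. Blumenthal, L.-S. Young, *Entropy, volume growth and SRB measures for Banach space mappings*, Invent. Math. 207 (2017).

[ER] J.-P. Eckmann, D. Ruelle, *Ergodic theory of chaos and strange attractors*, Rev. Modern Phys. 57 (1985).

[F] D.-J. Feng, *Dimension of invariant measures for affine iterated function systems*, Duke Math. J. 172 (2023).

[GQ] C. González-Tokman, A. Quas, *A semi-invertible operator Oseledets theorem*, Ergodic Theory Dynam. Systems 34 (2014).

[LL] F. Ledrappier, P. Lessa, *Exact dimension of Furstenberg measures*, arXiv:2105.11712; *Exact dimension of dynamical stationary measures*, arXiv:2303.13341.

[LM] F. Ledrappier, M. Misiurewicz, *Dimension of invariant measures for maps with exponent zero*, Ergodic Theory Dynam. Systems 5 (1985).

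[LR] T. Leighton, S. Rao, *Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms*, J. ACM 46 (1999).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[M1] R. Mañé, *A proof of Pesin's formula*, Ergodic Theory Dynam. Systems 1 (1981).

[M2] R. Mañé, *On the dimension of the compact invariant sets of certain non-linear maps*, Lecture Notes in Math. 898 (1981).

[Mu] S. Mukherjee, *Exact dimensionality of stationary measures for random diffeomorphisms with all Lyapunov exponents equal and negative*, arXiv:2609.10538.

[QX] M. Qian, J.-S. Xie, *Entropy formula for endomorphisms: relations between entropy, exponents and dimension*, Discrete Contin. Dyn. Syst. 21 (2008).

[R] A. Rapaport, *Exact dimensionality and Ledrappier–Young formula for the Furstenberg measure*, arXiv:2007.06326.

[S] L. Shu, *Dimension theory for invariant measures of endomorphisms*, Comm. Math. Phys. 298 (2010).

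[T] P. Thieullen, *Entropy and the Hausdorff dimension for infinite-dimensional dynamical systems*, J. Dynam. Differential Equations 4 (1992).

[Y] L.-S. Young, *Dimension, entropy and Lyapunov exponents*, Ergodic Theory Dynam. Systems 2 (1982).
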